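\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amssymb,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cJ{\mathcal J}
\newcommand\cP{\mathcal P}
\newcommand\bG{\mathbf G}
\newcommand\bh{\mathbf h}
\newcommand\supp{\operatorname{supp}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Dir{\operatorname{Dir}}
\newcommand\im{\operatorname{Im}}
\newcommand\cur[1]{\llbracket #1\rrbracket}
\newcommand\ip[2]{\langle #1,#2\rangle}

\begin{document}

\title[Minimizing surfaces with analytic boundary]{Area-minimizing surfaces with real analytic boundary have finitely many singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove White's conjecture that a two-dimensional area-minimizing integral current in Euclidean space, bounded by real analytic curves, has finitely many singular points and finite topological type, in any codimension. At a boundary point the role of Almgren's center manifold is taken by exact minimal discs through the boundary curve, fitted anew at each scale.
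\end{abstract}

\maketitle

\section{Introduction}

This paper concerns two-dimensional area-minimizing integral currents $T$ in $\R^{2+n}$. Their interior structure is described by the following theorem of Chang \cite{Ch}. It builds on Almgren's work \cite{Alm}, and its proof was completed by De Lellis, Spadaro and Spolaor \cite{DSS}.

\begin{theorem}\label{t:chang}
Near a point $p\in\supp T\setminus\supp\partial T$, the current $T$ is a finite sum, with positive integer multiplicities, of branched minimal discs which are embedded away from $p$ and meet only at $p$.
\end{theorem}

The boundary is harder. Call a point \emph{regular} if near it $\supp T$ lies in a smooth embedded surface, and \emph{singular} otherwise. For a smooth boundary of multiplicity one, all boundary points are regular if $n=1$, by Hardt and Simon \cite{HS}. Points of density $\frac12$ are regular for every $n$, by Allard \cite{All}. In general, however, further sheets of $T$ may pass through a boundary point. De Lellis, De Philippis, Hirsch and Massaccesi \cite{DDHM} proved that regular points are dense in the boundary, and that singular points can accumulate at a $C^\infty$ boundary. In a smooth ambient metric the genus can even be infinite \cite{DDH}.

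White \cite{Wh} excluded boundary branch points for classical area-minimizing surfaces with real analytic boundary, and conjectured that minimizing currents with such boundaries have finitely many singularities. De Lellis and Zhao \cite{DZ} proved the linearized statement, for multivalued minimizers of the Dirichlet energy. Our main result is the conjecture itself.

\begin{theorem}\label{t:white}
Let $\Gamma\subset\R^{2+n}$ be a finite union of disjoint, oriented, real analytic simple closed curves, and let $T$ be an area-minimizing integral current with $\partial T=\cur\Gamma$. Then $T$ has finitely many singular points, in the interior and at the boundary. Moreover $T=\Phi_\#\cur S$, where $S$ is a compact, possibly disconnected, Riemann surface with boundary and $\Phi$ is a conformal harmonic map without boundary branch points.
\end{theorem}

Thus, for analytic curves, every Federer--Fleming solution of Plateau's problem is a classical one of finite genus. The theorem follows from a local statement which allows any boundary multiplicity. We write $\theta(T,p)$ for the density.

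\begin{theorem}\label{t:split}
Let $T$ be area-minimizing near $p\in\Gamma$, with $\partial T=q\cur\Gamma$ for an embedded real analytic arc $\Gamma$ and an integer $q\ge1$. Then, in a neighborhood of $p$,
\[
T=T_1+T_2,\qquad \|T\|=\|T_1\|+\|T_2\|,\qquad \partial T_2=0,\qquad \theta(T_1,p)=q/2 .
\]
\end{theorem}

In the interior, one measures how fast the sheets of $T$ separate by comparing them with a center manifold, which approximates their average (see \cite{DS2} for the simplest case). At the boundary the comparison surface must contain $\Gamma$, and the average does not. A boundary center manifold is built in \cite{DDHM}, but only at points where the density has a local minimum along $\Gamma$.

We compare $T$ instead with the minimal discs through $\Gamma$ given by Bj\"orling's formula. The main step is to show that $T$ cannot be approximated to infinite order by these discs unless it lies in one of them. We prove a three circles inequality for the distance from $T$ to the discs whose Bj\"orling data are polynomials of degree $K$. Its nonlinear errors are superlinear in the distance and only \emph{polynomial in $K$}. This lets us choose $K$ after the starting scale, and no center manifold has to be constructed.

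Several ingredients are borrowed. The linear model comes from \cite{DDHM,DZ}, and our analysis of its homogeneous solutions is close to that of \cite{DZ}. The Fourier competitor is the one of \cite{Ch,DS1}, and Appendix~\ref{s:app} adapts ideas of \cite{DS3} to the boundary. In the interior, comparison with classical minimal surfaces appears in \cite{BDF}, and a frequency function which avoids the center manifold appears in \cite{KW}.

Our argument is confined to dimension two and to the Euclidean metric. Appendix~\ref{s:ex} shows that for $C^\infty$ boundaries the genus can be infinite even in Euclidean $\R^4$.

\section{Preliminaries}

\subsection{Some notation}
Let $T,\Gamma,q$ be as in Theorem~\ref{t:split}, with $p=0$. We say that $T$ \emph{splits} if near $0$ we have $T=T_1+T_2$ with $\|T\|=\|T_1\|+\|T_2\|$, $\partial T_2=0$ and $0\in\supp T_2$. Both summands are then minimizing.

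Suppose that near $0$ the set $\supp T\setminus\{0\}$ is the disjoint union of two relatively closed sets, one of which misses $\Gamma$ and accumulates at $0$. Then $T$ splits. Indeed the restriction of $T$ to that set has no boundary away from $0$, and none at $0$ because $\|T\|(B_r)=O(r^2)$.

We write $D_r=\{|z|<r\}\subset\mathbb C$, and $R$, $\Theta$ for the vector fields $z$, $iz$. We fix the weights
\[
\varphi(z)=(1-|z|^2)_+^4,\qquad \chi(z)=\tfrac1{10}(1-|z|^2)_+^5,\qquad\text{so that}\quad D\chi=-\varphi R,\quad\chi\le\varphi .
\]
Large constants $C$ and small exponents $\gamma>0$ may change from line to line. They never depend on the parameter $K$ introduced below.

\subsection{Tangent cones}
By \cite{HM} for $q=1$ and \cite{DNS} in general, $T$ has a unique tangent cone at $0$, which is approached at a power rate. In particular, for some $\beta>0$, the set $\supp T\cap B_r$ lies within $O(r^{1+\beta})$ of the cone.

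\begin{lemma}\label{l:cone}
Either $\theta(T,0)=q/2$, or $T$ splits, or, after a rotation,
\begin{equation}\tag{H}
\text{the tangent cone is }\ Q\cur\pi+q\cur{\pi^+}\ \text{ for an integer }Q\ge1,
\end{equation}
where $\pi=\mathbb C\times\{0\}$ and $\pi^+=\pi\cap\{\im z>0\}$.
\end{lemma}

\begin{proof}
By \cite[4.2.25]{Fed} the link is a sum, without cancellation, of simple closed curves and of $q$ simple arcs joining the two unit vectors tangent to $\Gamma$. The cone over any part of this sum is minimizing. Hence the closed curves are great circles and the arcs are half great circles.

If a circle meets another of these curves, we can enter the common point along one curve and leave along the other. The cone over this path cannot have a crease, so the oriented tangents agree. Therefore two circles are equal or disjoint. A circle which meets an arc contains it, passes through its endpoints, and so contains all the arcs. The three alternatives correspond to: no circles; some circle disjoint from the arcs; all circles containing the arcs.
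\end{proof}

From now on we assume (H), unless stated otherwise.

\subsection{Minimal discs through the boundary}
Let $c(t)$ parametrize $\Gamma$ by arclength, with $c(0)=0$. Let $e_0,\dots,e_n$ be an analytic orthonormal normal frame along $\Gamma$ such that $c',e_0,\dots,e_n$ is the standard basis at $0$. Extend these functions holomorphically. We consider power series
\[
g(z)=\sum_{k\ge1}g_kz^k,\quad g_k\in\R^n,\qquad\text{with norms}\qquad [g]_r=\sum_k(1+k)^4|g_k|r^k .
\]
All data $g$ below have this form; in particular $g(0)=0$. Bj\"orling's formula is
\begin{equation}\label{e:bj}
X_g(z)=\operatorname{Re}c(z)+\im\int_0^z\nu_g,\qquad \nu_g=\sqrt{1-g\cdot g}\;e_0+\sum_{a=1}^ng^ae_a ,
\end{equation}
where the dot product is complex bilinear. Since $(c'-i\nu_g)\cdot(c'-i\nu_g)=0$, the map $X_g$ is conformal and harmonic. It parametrizes a minimal disc $M_g$ tangent to $\pi$ at $0$, and it maps the real axis to $\Gamma$.

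Let $N_g$ be the $(2+n)\times n$ matrix of the normal frame of $M_g$ obtained by Gram--Schmidt from the last $n$ coordinate vectors. Define coordinates $(z,y)=(z_g,y_g)$ by $\Psi_g(z,y)=X_g(z)+N_g(z)y$.

Call $(g,r)$ a \emph{small pair} if $A:=r+[g]_r$ is below a fixed small constant. To \emph{normalize} a small pair means to dilate by $1/r$, so that $r$ becomes $1$. After this, $\Psi_g$ is $CA$-close to the identity in $C^4$ on $\bar D_1\times\bar B^n_1$ and depends smoothly on $g$. In these coordinates $T$ lies in $\{|y|\le\frac12\}$, its boundary is $q$ times the real diameter, and it projects with multiplicity $Q+q$ on the upper half disc and $Q$ on the lower one. We set
\[
\bh(g,r)=\sup_{\supp T\cap\{|z_g|<r\}}|y_g|,\qquad
F(g,r)=\frac1{r^2}\int\varphi(z_g/r)\,|y_g|^2\,\mu_g^{-2}\,d\|T\| ,
\]
where $\mu_g(z)^2|dz|^2$ is the metric of $M_g$. Note that $r^2F(g,r)$ is nondecreasing in $r$.

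Let $W_y$ be the shape operator of $M_g$ in the direction $N_gy$. Put $\omega=N_g^TdN_g$, $\nabla=D+\omega$ and $V(y,y)=\mu^2|W_y|^2$. For a normalized pair, $\omega$ and $V$ are $O(A)$ in $C^2$. The Euclidean metric is
\begin{equation}\label{e:metric}
|(I-W_y)\,dX_g|^2+|dy+\omega y|^2,\qquad\text{and}\qquad \mu^2\det(I-W_y)=\mu^2-\tfrac12V(y,y),
\end{equation}
the last identity because $W_y$ is traceless. The second variation of $M_g$ is
\[
\cJ(u)=\int|\nabla u|^2-V(u,u).
\]

\subsection{Lipschitz approximation}\label{s:lip}
Let $\cA=\cA_{Q+q}(\R^n)$ be Almgren's space of unordered $(Q+q)$-tuples. We use two standard facts from \cite{DS1}: there is a biLipschitz embedding $\xi:\cA\to\R^N$, and Lipschitz maps from subsets of Euclidean spaces into $\cA_k(\R^n)$ extend with comparable Lipschitz constant.

Let $\cA_0\subset\cA$ be the set of tuples containing $0$ at least $q$ times. It is biLipschitz equivalent to $\cA_Q(\R^n)$. Put $\iota=(\xi,\dist(\cdot,\cA_0))$. There is a Lipschitz map $\varrho:\R^{N+1}\to\cA$ with
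\begin{equation}\label{e:retr}
\varrho\circ\iota=\mathrm{id},\qquad \varrho(\R^N\times\{0\})\subset\cA_0 .
\end{equation}
To see this, first extend $\iota^{-1}$ from $\iota(\cA_0)$ to an $\cA_0$-valued Lipschitz map on $\R^N\times\{0\}$. Together with $\iota^{-1}$ on $\iota(\cA)$ this is still Lipschitz, because the last coordinate of $\iota$ is the distance to $\cA_0$. Then extend once more.

A Lipschitz map $f$ from a disc to $\cA$ is \emph{anchored} if it takes values in $\cA_0$ where $\im z\le0$. Its \emph{sheets} $f_i$ are its $Q+q$ values on the upper half plane, and the $Q$ values left after discarding $q$ zeros on the lower one. Let $\bG_f$ be the graph of the sheets. Integrals involving $f$, such as $\cJ(f)$ or the Dirichlet energy $\Dir(f)$, are summed over the sheets.

The sum of the sheets is Lipschitz across the real axis. If $j$ is a Lipschitz function vanishing on the real axis, subtracting it from every sheet gives an anchored map $f-j$. For functions defined sheet by sheet we put
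\[
\ip uv_s=e^{-2s}\int\varphi(e^{-s}z)\sum_iu_i\cdot v_i,\qquad \|u\|_s^2=\ip uu_s ,
\]
a single-valued function being repeated on every sheet. Then
\[
\partial_s\ip uv_s=\ip{\nabla_Ru}v_s+\ip u{\nabla_Rv}_s .
\]

The next proposition is proved in Appendix~\ref{s:app}.

\begin{propos}\label{p:approx}
There are $C,C_0,\gamma>0$ with the following property. Take a normalized small pair and an integer $K\ge100$, and set $\tau=1/(12K)$ and $h=\bh(g,1-\tau)$. Then
\begin{equation}\label{e:height}
h^2\le K^CF(g,1).
\end{equation}
If $h\le K^{-C_0}$, there is an anchored map $f$ on $D_{1-5\tau}$ such that:
\begin{itemize}
\item[(a)] $|f_i|\le h$, $\operatorname{Lip}(f)\le1$ and $\|Df\|_{L^{2+\gamma}}\le K^Ch$;
\item[(b)] $T=\bG_f$ over the complement of a set $Z$ with $|Z|+\|T\|(Z\times\R^n)\le K^Ch^{2+\gamma}$;
\item[(c)] over $D_{1-6\tau}$, the support of $T$ lies within $K^Ch^{1+\gamma}$ of that of $\bG_f$;
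\item[(d)] if $w$ is anchored, $\|w\|_\infty\le\frac12$ and $w=f$ outside a compact subset of $D_{1-5\tau}$, then
\[
\cJ(f)\le\cJ(w)+K^Ch^{2+\gamma}+C\|w\|_\infty\int\big(|Dw|^2+|w|^2\big).
\]
\end{itemize}
\end{propos}

\subsection{Two technical lemmas}
We keep the setting of Proposition~\ref{p:approx}. Let $\cP_K$ be the space of polynomials $P$ of degree at most $K+1$, with coefficients in $\R^n$ and $P(0)=P'(0)=0$. Set
\[
j_P=N_g^T\,\tfrac d{dt}\big|_{t=0}X_{g+tP'} .
\]
This is a Jacobi field, that is a critical point of $\cJ$, and it vanishes on the real axis. If $\delta=[P']_1$ is small, Taylor expansion of $\Psi_{g+P'}$ gives
\begin{equation}\label{e:change}
z_{g+P'}=z_g+O(\delta),\quad y_{g+P'}=y_g-j_P(z_g)+O(\delta^2+\delta|y_g|),\quad \mu_{g+P'}=\mu_g+O(\delta).
\end{equation}
This holds for power series as well as polynomials.

The first lemma says that these Jacobi fields are almost preserved by the radial derivative, \emph{uniformly in the degree}.

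\begin{lemma}\label{l:jac}
For $P\in\cP_K$ and $s\le0$ we have $|j_P-\im P|\le CA\sup_{D_1}|P|$ and
\begin{equation}\label{e:inv}
\|\nabla_Rj_P-j_{zP'}\|_s\le CA\|j_P\|_s .
\end{equation}
If $-3/K\le s\le0$, then $K^{-C}[P']_1\le\|j_P\|_s\le C[P']_1$.
\end{lemma}

\begin{proof}
By \eqref{e:bj}, $j_P=N^T\im\int_0^zBP'$, where $B=\partial\nu_g/\partial g$ is holomorphic. Both $B$ and $N$ are $CA$-close in $C^2$ to the inclusion $\R^n\subset\R^{2+n}$. Integration by parts gives
\[
\int_0^zBP'=BP-\int_0^zB'P,\qquad \int_0^zB\,(zP')'=zBP'-zB'P+\int_0^z(zB')'P .
\]
The radial derivative of $\int_0^zBP'$ is $zBP'$. Hence both $j_P-\im P$ and $\nabla_Rj_P-j_{zP'}$ are bounded pointwise by $CA\big(|P(z)|+\int_0^1|P(tz)|\,dt\big)$.

The mean of $|P|^2$ on circles increases with the radius, and it equals twice the mean of $|\im P|^2$. So the norm of this bound is at most $CA\|P\|_s$, and $\|j_P\|_s$ is comparable with $\|P\|_s$. This proves \eqref{e:inv}. The last assertion holds because monomials are orthogonal for radial weights, and $\|z^k\|_s\ge K^{-C}$ for $k\le K+1$ in the given range of $s$.
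\end{proof}

Put $\chi_s(z)=\chi(e^{-s}z)$ and $E_s(u,v)=\int\chi_s\,(\nabla u\cdot\nabla v-V(u,v))$. In the next lemma and in Lemma~\ref{l:three}, $\approx$ denotes equality up to an error $K^Ch^{2+\gamma}$.

\begin{lemma}\label{l:var}
Let $-5\le s\le-1/K$. Let $v=f-j_P$ and $j=j_{\tilde P}$, where $P,\tilde P\in\cP_K$ satisfy $[P']_1,[\tilde P']_1\le K^Ch$. Set $a=\|\nabla_Rv\|_s$ and $b=\|\nabla_\Theta v\|_s$. Then
\begin{gather}
\ip{\nabla_Rv}v_s\approx E_s(v,v),\qquad \partial_s\ip{\nabla_Rv}v_s\approx\partial_sE_s(v,v)=a^2+b^2+O(A)\|v\|_s^2,\label{e:out}\\
\ip{\nabla_Rv}j_s\approx E_s(v,j)=\ip v{\nabla_Rj}_s,\label{e:sym}\\
|a^2-b^2|\le CA\|v\|_s(a+b)+K^Ch^{2+\gamma}.\label{e:in}
\end{gather}
\end{lemma}

\begin{proof}
Testing the Jacobi equation for $j$ with the Lipschitz function $\chi_s\sum_iv_i$ gives the equality in \eqref{e:sym}. Similarly, if $w$ is anchored and equals $v$ outside a compact set, testing the equation for $j_P$ with $\sum w_i-\sum v_i$ gives $\cJ(w+j_P)-\cJ(f)=\cJ(w)-\cJ(v)$. So $v$ inherits from (d) an almost minimality property.

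Let $v^t$ be a compactly supported anchored variation with $\|v^t\|_\infty+\|Dv^t\|_{L^2}\le K^Ch$ and $\cJ(v^t)=\cJ(v)+t\,\dot\cJ+O(K^Ct^2h^2)$. Taking $t=\pm h^{\gamma/2}$ yields $\dot\cJ\approx0$, with a smaller $\gamma$. The variations with sheets
\[
v_i+t\chi_sv_i,\qquad v_i+t(\partial_s\chi_s)v_i,\qquad v_i+t\chi_sj
\]
give the three approximate identities in \eqref{e:out} and \eqref{e:sym}.

Finally, let $Y=\chi_sR$, which is tangent to the real axis, and take
\[
v_i^t(z)=(I+t\,\omega(Y))\,v_i(z+tY(z)).
\]
A change of variables shows that $\cJ(v^t)$ has the required expansion, with
\[
\dot\cJ=\int\big(2\nabla_kv\cdot\nabla_lv-|\nabla v|^2\delta_{kl}\big)\partial_kY_l+O(A)\int|Y||v||\nabla v| .
\]
The last term comes from $V$ and from the curvature of $\nabla$. The first integral equals $b^2-a^2$. The second is at most $C\|v\|_s(a+b)$, since $\chi\le\varphi$. This is \eqref{e:in}.
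\end{proof}

\section{The approximation scheme and the main theorems}

The scheme improves the disc $M_g$ by one monomial at a time. The first proposition describes one step.

\begin{propos}\label{p:step}
Assume \textup{(H)} and let $g$ be a polynomial. Then one of the following holds:
\begin{itemize}
\item[(i)] $T$ splits;
\item[(ii)] $\bh(g,r)=O(r^k)$ for every $k$;
\item[(iii)] there are an integer $\alpha\ge2$ and a polynomial $\tilde g$ with
\[
\liminf_{r\to0}r^{-\alpha}\bh(g,r)>0\qquad\text{and}\qquad\bh(\tilde g,r)=o(r^\alpha).
\]
\end{itemize}
\end{propos}

If the scheme never stops, it produces only a formal series, which need not converge a priori. The second proposition deals with this case.

\begin{propos}\label{p:ucp}
Assume \textup{(H)}. Suppose that for every $k$ there is a polynomial $g$ with $\bh(g,r)=O(r^k)$. Then near $0$ the support of $T$ lies in some $M_g$.
\end{propos}

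\begin{proof}[Proof of Theorem~\ref{t:split}]
We first show that (H) implies that $T$ splits. Apply Proposition~\ref{p:step} to $g=0$, and apply it again to $\tilde g$ whenever (iii) occurs. The exponents $\alpha$ increase strictly. So either (i) occurs, or Proposition~\ref{p:ucp} applies. In the latter case the constancy theorem gives $T=Q\cur{M_g}+q\cur{M_g^+}$, with $M_g^+$ the image of the upper half disc, and $T$ splits again.

By Lemma~\ref{l:cone}, $T$ therefore splits unless $\theta(T,0)=q/2$. Each splitting lowers the density of the part carrying the boundary by at least $1$, so finitely many splittings prove the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:white}]
Fix $p\in\Gamma$ and apply Theorem~\ref{t:split} with $q=1$. By Allard's theorem \cite{All}, $T_1=\cur\Sigma$ for an embedded surface $\Sigma$ with boundary $\Gamma$. By Lewy's theorem \cite{Le}, $\Sigma$ extends across $\Gamma$ to an analytic minimal surface $\hat\Sigma$. By Theorem~\ref{t:chang}, $T_2$ is a sum of branched discs meeting only at $p$.

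Let $\Delta$ be one of these discs, and suppose that $p$ is not isolated in $\Delta\cap\Sigma$. The preimage of $\Sigma$ in the parameter domain of $\Delta$ is semianalytic, so $\Delta\cap\Sigma$ contains an arc. There are two cases.
\begin{itemize}
\item If the arc leaves $\Gamma$, it contains an interior regular point of $T$, by Theorem~\ref{t:chang}. Near that point $\Delta$ and $\Sigma$ coincide.
\item If the arc lies in $\Gamma$, the proof of Lemma~\ref{l:cone} shows that $\Delta$ and $\hat\Sigma$ are tangent along it. They then coincide locally, by uniqueness in Bj\"orling's problem.
\end{itemize}
In both cases $\Delta=\hat\Sigma$ near $p$, by analytic continuation. Hence all points near $p$, other than $p$, are regular. With Theorem~\ref{t:chang} and the compactness of $\supp T$, this shows that the singular set is finite.

Separating the finitely many discs and half discs at each singular point turns $\supp T$ into a compact Riemann surface with boundary. On it, the multiplicity of $T$ is locally constant off $\Gamma$ and jumps by one across $\Gamma$. Let $S$ be the disjoint union, over $k\ge1$, of the closures of the sets where the multiplicity is at least $k$. Near its boundary, $S$ is mapped onto the embedded surfaces $\Sigma$.
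\end{proof}

\section{Contact of finite order}

In this section we prove Proposition~\ref{p:step}. We fix $g$, take $K=100$, and put $H(s)=F(g,e^s)$. Constants may depend on $g$ and $T$.

\subsection{A differential inequality}
Suppose that $\bh(g,r)=O(r^\kappa)$. We may assume $\beta\le1$, so that this holds with $\kappa=1+\beta$, and we only consider $\kappa\ge1+\beta$.

For small $r$, apply Proposition~\ref{p:approx} to $(g,4r)$ and scale back, obtaining $f=f_r$ on a disc containing $\bar D_{3r}$. Here $A\le Cr$, and the normalized height is $O(r^{\kappa-1})=O(r^\beta)$. Thus all errors in Lemma~\ref{l:var}, and all terms containing $\omega$ or $V$, are $O(r^{2\kappa+\gamma})$, with $\gamma$ independent of $\kappa$. In this section $\approx$ refers to errors of that size.

By (a) and (b) of Proposition~\ref{p:approx}, $H$ and its first two derivatives agree with those of $\|f\|_s^2$ up to such errors. Hence, for $r\le e^s\le3r$,
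\begin{equation}\label{e:HHH}
H\approx\|f\|_s^2,\qquad \tfrac12H'\approx\ip{\partial_Rf}f_s\approx\int\chi_s|Df|^2,\qquad \tfrac14H''\approx\|\partial_Rf\|_s^2\approx\|\partial_\Theta f\|_s^2 .
\end{equation}

Fix $\rho\le3r$. Choose Lipschitz selections of the sheets on the two halves of $\partial D_\rho$ and match them on the real axis. This decomposes the trace of $f$ into:
\begin{itemize}
\item closed curves, parametrized by $\vartheta\in[0,2\pi k]$ with $1\le k\le Q$;
\item $q$ arcs, parametrized by $\vartheta\in[0,(2k+1)\pi]$ with $0\le k\le Q$, and vanishing at both ends.
\end{itemize}
Expand the closed curves in Fourier series and the arcs in sine series. All frequencies $\lambda$ are multiples of $\sigma=1/(2Q+1)!$. Let $m_\lambda$ be the total squared $L^2(d\vartheta)$ norm of the terms of frequency $\lambda$.

The harmonic extension of these curves has energy $\sum\lambda m_\lambda$ and obeys the maximum principle. It can be approximated in energy by anchored Lipschitz maps with the same trace. So (d) gives $\Dir(f,D_\rho)\le\sum\lambda m_\lambda+Cr^{2\kappa+\gamma}$. For $\alpha,\alpha'\in\sigma\N$ it follows that
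\begin{equation}\label{e:four}
\sum_\lambda(\lambda-\alpha)(\lambda-\alpha')m_\lambda\le\int_{\partial D_\rho}\big(|\partial_\Theta f|^2+\alpha\alpha'|f|^2\big)d\vartheta-(\alpha+\alpha')\Dir(f,D_\rho)+Cr^{2\kappa+\gamma}.
\end{equation}
The left side is nonnegative if $|\alpha-\alpha'|\le\sigma$. Integrating against $e^{-2s}\varphi(e^{-s}\rho)\rho\,d\rho$ and using \eqref{e:HHH}, we obtain
\begin{equation}\label{e:ode}
(\partial_s-2\alpha)(\partial_s-2\alpha')H\ge-Ce^{(2\kappa+\gamma)s}\qquad\text{for }\alpha,\alpha'\in\sigma\N,\ |\alpha-\alpha'|\le\sigma .
\end{equation}

\subsection{The order of contact}
We may assume $\gamma<2\sigma$. Let $\alpha\in\sigma\N$ satisfy $\alpha-\sigma<\kappa\le\alpha$. Since $H$ and $H'$ are $O(e^{2\kappa s})$, we can integrate \eqref{e:ode} with $\alpha'=\alpha-\sigma$ from $-\infty$. This gives
\begin{equation}\label{e:low}
H'-2\alpha H\ge-Ce^{(2\kappa+\gamma)s}.
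\end{equation}
Integrating from $s$ to a fixed $s_0$ and using \eqref{e:height}, we can replace $\kappa$ by $\min\{\alpha,\kappa+\gamma/3\}$. After finitely many repetitions we reach $\kappa=\alpha$.

Now put $G=e^{-2\alpha s}H$. By \eqref{e:low}, $G'\ge-Ce^{\gamma s}$. By \eqref{e:ode} with $\alpha'=\alpha+\sigma$, $G''-2\sigma G'\ge-Ce^{\gamma s}$, and integration from $s$ to $s_0$ gives $G'\le Ce^{\gamma s}$. Therefore
\begin{equation}\label{e:rate}
|G'|\le Ce^{\gamma s},\qquad G=G_0+O(e^{\gamma s}).
\end{equation}
If $G_0=0$, then \eqref{e:height} allows some $\kappa>\alpha$, and we pass to $\alpha+\sigma$. So either (ii) holds, or we stop at some $\alpha>1$ with $G_0>0$. We assume the latter; then $\bh(g,r)$ is comparable with $r^\alpha$.

\subsection{The blow-up}
Let $u_r(z)=r^{-\alpha}f_r(rz)$, for $r=2^{-k}$. By \eqref{e:HHH},
\[
\|\partial_Rf_r-\alpha f_r\|_s^2\approx\tfrac14e^{2\alpha s}G''(s).
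\]
Integrate over $\frac52r\le e^s\le3r$ and use \eqref{e:rate}. We get $\int_{D_2}|\partial_Ru_r-\alpha u_r|^2\le Cr^\gamma$.

The maps $f_r$ and $f_{r/2}$ agree outside the small sets of (b). Hence the $L^2(D_2)$ distance between $u_r$ and $u_{r/2}$ is $O(r^\gamma)$, and the whole sequence converges to an $\alpha$-homogeneous map $u$. It is nonzero because $G_0>0$. By (a) and Morrey's embedding the convergence is uniform. By (c), the images of $\supp T$ under $(z,y)\mapsto(z/r,y/r^\alpha)$ lie over $D_2$ in arbitrarily small neighborhoods of the graph of $u$.

The same integration applies to \eqref{e:four} with $\alpha'=\alpha$. It provides radii $\rho\in[r,2r]$ at which $\sum(\lambda-\alpha)^2m_\lambda=o(r^{2\alpha})$. Consequently the trace of $u$ on $\partial D_1$ consists of closed curves $a\cos\alpha\vartheta+b\sin\alpha\vartheta$ and of $q$ arcs $b\sin\alpha\vartheta$, with $a,b\in\R^n$ depending on the curve. In particular $u$ is Lipschitz and anchored.

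Next, $u$ minimizes the Dirichlet energy among anchored maps $w$ which equal $u$ outside $D_{3/2}$. To see this, join $w$ to $u_r$ across $D_{3/2+t}\setminus D_{3/2}$ by $\varrho(\zeta\,\iota(u_r)+(1-\zeta)\iota(u))$, with $\zeta$ a cutoff. This map is anchored by \eqref{e:retr}. By (a) and uniform convergence, its energy on the annulus tends to $0$ as $r\to0$ and then $t\to0$. Now apply (d) and lower semicontinuity.

Suppose that two branches of $u$, on opposite sides of a ray, agree on the ray. Joined together they form a function which can be varied freely, even if the ray is real. By minimality this function is harmonic. We deduce:
\begin{itemize}
\item[($*$)] if two portions of the above curves pass through the same point, and at least one of them does not end there, then they coincide near that point.
\end{itemize}

Consider an arc of length $(2k+1)\pi$ with $k\ge1$. The difference
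\[
\sin\alpha(\vartheta+2\pi)-\sin\alpha\vartheta=2\sin(\alpha\pi)\cos\alpha(\vartheta+\pi)
\]
vanishes somewhere in $[0,\pi]$, because $\alpha>1$. By ($*$) the arc is $2\pi$-periodic, so it is the sum of an arc of length $\pi$ and of closed curves. We may thus assume that all arcs have length $\pi$. Since $Q\ge1$, there is at least one closed curve.

If some closed curve meets no arc, then by ($*$) its image is a connected component of the graph of $u$ over $\partial D_1$. As $u$ is the limit at \emph{all} dyadic scales, this component determines a relatively open and closed part of $\supp T\setminus\{0\}$ near $0$. That part misses $\Gamma$, and it accumulates at $0$ by (b). So $T$ splits, which is (i).

Otherwise every closed curve meets an arc. By ($*$) it continues that arc, so it passes through the common endpoints of all the arcs and continues each of them. Then all sheets of $u$ equal $b\,\im z^\alpha$ for a single $b\ne0$, and $\alpha$ is an integer. Put $\tilde g=g+\alpha bz^{\alpha-1}$. By \eqref{e:change} and Lemma~\ref{l:jac}, $\bh(\tilde g,r)=o(r^\alpha)$. This is (iii). \qed

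\section{Proof of Proposition~\ref{p:ucp}}

We begin with a three circles inequality for the distance to the Jacobi fields.

\begin{lemma}\label{l:three}
In the setting of Proposition~\ref{p:approx}, let $H(s)=\min_{P\in\cP_K}\|f-j_P\|_s^2$ and $H_l=H(-l/K)$. Then for every $d\in[0,1]$,
\[
e^{-d}H_1+e^dH_3\ge2H_2-\frac{CA}K\,H_1-K^Ch^{2+\gamma}.
\]
\end{lemma}

\begin{proof}
Let $s\in[-3/K,-1/K]$. The minimizer $P(s)$ is $C^1$ in $s$, and $[P(s)']_1\le K^Ch$ by Lemma~\ref{l:jac}. Put $v=f-j_{P(s)}$ and $E(s)=E_s(v,v)$, and drop the index $s$ from the norms.

The map $v$ is orthogonal to every $j=j_{\tilde P}$ with $\tilde P\in\cP_K$. Since $z\tilde P'\in\cP_K$, \eqref{e:inv} gives
\begin{equation}\label{e:orth}
|\ip v{\nabla_Rj}|\le CA\|v\|\,\|j\| .
\end{equation}
Let $\dot\jmath=\partial_sj_{P(s)}$. Differentiating the orthogonality relation, we find
\[
\ip{\dot\jmath}j=\ip{\nabla_Rv}j+\ip v{\nabla_Rj}.
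\]
By \eqref{e:sym}, applied with $\|j\|=h$, and by \eqref{e:orth}, it follows that $\|\dot\jmath\|\le CA\|v\|+K^Ch^{1+\gamma}$.

Orthogonality and \eqref{e:out} give $H'=2\ip{\nabla_Rv}v\approx2E$. Moreover, with $a,b$ as in Lemma~\ref{l:var},
\[
E'=a^2+b^2+O(A)H-2\ip v{\nabla_R\dot\jmath}\ge2a^2-CAa\sqrt H-CAH-K^Ch^{2+\gamma},
\]
where we used \eqref{e:sym}, \eqref{e:orth} and \eqref{e:in}.

Let $\lambda=Kd/2$ and $x=\|\nabla_Rv-\lambda v\|$. Then $a^2\approx x^2+2\lambda E-\lambda^2H$ and $a\le x+\lambda\sqrt H$. Absorbing $CAx\sqrt H$ by Young's inequality, we get
\[
E'-4\lambda E+2\lambda^2H\ge-CAKH-K^Ch^{2+\gamma}.
\]
Put $\psi(s)=e^{-2\lambda(s+2/K)}$, which lies in $[e^{-1},e]$, and $U=\psi\,(E-\lambda H)$. Since $e^{2s}H$ is nondecreasing, $H\le CH_1$ on our interval. We have shown that
\[
(\psi H)'\approx2U,\qquad U'\ge-CAKH_1-K^Ch^{2+\gamma}.
\]
Integrating twice bounds the second difference of $\psi H$ with step $1/K$ from below, and this is the claim.
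\end{proof}

The next lemma transfers this to the discs themselves.

\begin{lemma}\label{l:comp}
There is $C_1$ with the following property. In the setting of Proposition~\ref{p:approx}, let $l\in\{1,2,3\}$, and let $\cB\subset\cP_K$ be a compact set with
\[
\{[P']_1\le K^{C_1}h\}\subset\cB\subset\{[P']_1\le K^{-C_1}\}.
\]
Then the minimum of $F(g+P',e^{-l/K})$ over $P\in\cB$ equals $H_l+O(K^Ch^3)$, and every minimizer satisfies $[P']_1\le K^{C_1}h$.
\end{lemma}

\begin{proof}
Let $s=-l/K$ and $\delta=[P']_1$. By \eqref{e:change}, the region $\{|z_{g+P'}|<e^s\}$ lies over $D_{1-5\tau}$. By \eqref{e:change}, \eqref{e:metric}, (a) and (b),
\[
\big|F(g+P',e^s)-\|f-j_P\|_s^2\big|\le K^C(h+\delta)^3 .
\]
Also $\|f-j_P\|_s\ge K^{-C}\delta-Ch$ by Lemma~\ref{l:jac}, while both quantities are at most $Ch^2$ at $P=0$. For $C_1$ large, the minimizers of both therefore have $\delta\le K^{C_1}h$, and the lemma follows.
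\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:ucp}]
For small $r$ put
\[
\eta(r)=\inf\{\bh(g,r):[g]_r\le r^{1/2}\}.
\]
Since $g(0)=0$, we have $[g]_{r'}\le(r'/r)[g]_r$ for $r'<r$. Hence $\eta$ is nondecreasing. By hypothesis $\eta(r)=O(r^k)$ for every $k$, and also $\bh(0,r)=O(r^2)$.

If $\eta(r)=0$ for some $r$, a minimizing sequence subconverges in $[\,\cdot\,]_{r/2}$ and we are done. Assume that $\eta>0$; we derive a contradiction.

\medskip
\emph{Step 1: the starting scale and the degree.}
The sets $\{\log r:2^{-\ell-1}<\eta(r)\le2^{-\ell}\}$ are bounded intervals which cover a half line. So infinitely many of them are longer than $\ell^{-2}$. Take such an $\ell$, very large, and a radius $\bar r$ with
\begin{equation}\label{e:plateau}
2^{-\ell-1}<\eta(r)\le2^{-\ell}\qquad\text{for }e^{-\ell^{-2}}\bar r\le r\le\bar r .
\end{equation}
Then $\bar r\to0$ as $\ell\to\infty$. Set
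\[
K=\ell^4,\qquad r_0=e^{-\ell^{-2}/2}\,\bar r,\qquad r_i=e^{-i/K}r_0,\qquad h_0=2^{-\ell}/r_0 .
\]
As $2^{-\ell}\le C_kr_0^k$ for every $k$, we have
\begin{equation}\label{e:tiny}
K^Cr_0^{-C}h_0^\gamma\to0\quad\text{as }\ell\to\infty,\qquad\text{for all fixed }C,\gamma>0 .
\end{equation}

Choose $g$ with $[g]_{\bar r}\le\bar r^{1/2}$ and $\bh(g,\bar r)\le2^{1-\ell}$. Let $g^0$ be its Taylor polynomial of degree $K$. Then $[g-g^0]_{r_{-1}}\le e^{1-\ell^2/2}$, so by \eqref{e:change}
\begin{equation}\label{e:g0}
\bh(g^0,r_0)\le C2^{-\ell},\qquad [g^0]_{r_i}\le r_i\,\bar r^{-1/2}.
\end{equation}

\medskip
\emph{Step 2: the best fits.}
Put $m_i=\min\{r_i/r_0,\,h_0^{1/2}\}$. For $i\ge1$, let $\cB_i$ be the set of polynomials $g$ of degree at most $K$ with $[g-g^0]_{r_i}\le m_i^{1/2}$. Let $g_i$ minimize $F(\cdot,r_i)$ on $\cB_i$, and let $F_i$ be the minimum. On polynomials of degree at most $K$, the norms $[\,\cdot\,]_{r_i}$ and $[\,\cdot\,]_{r_{i+1}}$ differ by a factor at most $e$.

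Let $\hat g=g^0$ if $r_{i-1}/r_0\ge h_0^{1/2}$, and $\hat g=0$ otherwise. In both cases
\[
\bh(\hat g,r_{i-1})\le Cm_ir_i,\qquad [\hat g-g^0]_{r_{i-1}}\le Cm_i .
\]
By \eqref{e:tiny}, Lemma~\ref{l:comp} applies to the pair $(\hat g,r_{i-1})$ and the set $\cB_i$. It gives
\begin{equation}\label{e:inside}
F_i\le Cm_i^2r_i^2,\qquad [g_i-g^0]_{r_i}\le K^Cm_i .
\end{equation}
So $g_i$ lies well inside $\cB_{i+1}$, $\cB_{i+2}$ and $\cB_{i+3}$. In particular $F_{i+1}\le e^{2/K}F_i$.

Now apply Proposition~\ref{p:approx} and Lemmas~\ref{l:three} and~\ref{l:comp} to the pair $(g_i,r_i)$. By \eqref{e:height} its normalized height satisfies $h^2\le K^CF_i/r_i^2\le K^Cm_i^2$. Its size is $A_i\le2r_i\bar r^{-1/2}+K^Cm_i$. Scaling back, we get for all $d\in[0,1]$
\begin{equation}\label{e:three}
e^{-d}F_{i+1}+e^dF_{i+3}\ge2F_{i+2}-\varepsilon_iF_i,\qquad \varepsilon_i=\frac{CA_i}K+K^Cm_i^\gamma .
\end{equation}
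By \eqref{e:tiny},
\begin{equation}\label{e:sum}
\sum_i\varepsilon_i\le C\bar r^{1/2}+K^Ch_0^{\gamma/3}\to0\qquad\text{as }\ell\to\infty .
\end{equation}

\medskip
\emph{Step 3: conclusion.}
Let $1\le i\le\ell^2/4$. By \eqref{e:g0}, \eqref{e:inside} and \eqref{e:tiny} we have $[g_i]_{r_{i+1}}\le r_{i+1}^{1/2}$. So \eqref{e:plateau} and \eqref{e:height} give
\[
4^{-\ell-1}\le\bh(g_i,r_{i+1})^2\le K^CF_i .
\]
On the other hand $F_1\le C4^{-\ell}$ by \eqref{e:g0}.

The numbers $d_i=\log(F_i/F_{i+1})$ are at least $-2/K$, and by the last two bounds those with $i<\ell^2/4-1$ have sum at most $C\log\ell$. Hence there is $i_0$ with $d_{i_0},d_{i_0+1}\le\frac12$.

Suppose that $d_i,d_{i+1}\le d$ for some $d\in[\frac12,1]$. Then $e^{-d}F_{i+1}\le F_{i+2}$ and $F_i\le e^2F_{i+2}$. So \eqref{e:three} yields
\[
e^dF_{i+3}\ge(1-e^2\varepsilon_i)F_{i+2},\qquad\text{and therefore}\qquad d_{i+2}\le d+C\varepsilon_i .
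\]
By induction and \eqref{e:sum}, $d_i\le1$ for all $i\ge i_0$, provided $\ell$ is large. Fix such an $\ell$. We conclude that
\[
\liminf_{i\to\infty}r_i^{-K}F_i>0 .
\]

By hypothesis there is a polynomial $g$ with $\bh(g,r)=O(r^K)$. By \eqref{e:change} this remains true after discarding its terms of degree greater than $K$. The truncated polynomial belongs to $\cB_i$ for large $i$, because $[g-g^0]_{r_i}=O(r_i)$. Hence $F_i=O(r_i^{2K})$, a contradiction.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{p:approx}}\label{s:app}

\subsection{Height bound}
Let $u=|y|^2=\dist(\cdot,M_g)^2$. The Hessian of $u/2$ has eigenvalue $1$ in the normal directions. Its other two eigenvalues are $-\kappa_i/(1-\kappa_i)$, where $\kappa_1=-\kappa_2=O(A|y|)$ are the eigenvalues of $W_y$. As $A$ is small, the trace of the Hessian of $u$ on any $2$-plane is at least $-Cu$.

The first variation of $T$ vanishes on vector fields which vanish on $\Gamma$, and both $u$ and $Du$ vanish there. Use the fields $(\rho^2-|x-x_0|^2)_+Du$ and $u\cdot(x-x_0)$, the latter cut off at radius $\rho$. As in \cite[Section 17]{Sim} we obtain
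\[
\frac d{d\rho}\Big(\rho^{-2}\int_{B_\rho(x_0)}u\,d\|T\|\Big)\ge-C\rho^{-1}\int_{B_\rho(x_0)}u\,d\|T\| .
\]
So $u(x_0)\le C\tau^{-2}\int_{B_{\tau/2}(x_0)}u\,d\|T\|$ for $x_0\in\supp T$ lying over $D_{1-\tau}$. On these balls $\varphi\ge\tau^4/C$, and \eqref{e:height} follows.

\subsection{Quasiminimality of the excess}
We now work with the flat metric in the coordinates $(z,y)$, and write $|\cdot|_*$ for norms in the true metric \eqref{e:metric}. For a unit simple $2$-vector $\xi$, let $\xi_0$ be its component along $\pi$. The excess measure of a current $S$ is
\[
e_S(B)=\int_{B\times\R^n}(1-\vec S_0)\,d\|S\| ,
\]
and we set $e=e_T$. By \eqref{e:metric}, $|\xi|_*^2=(\mu^2+O(|y|^2))^2\xi_0^2+b^2$, with $b=(1+O(A))(1-\xi_0^2)^{1/2}+O(|y|)$. Hence
\[
C^{-1}(1-\xi_0)-C|y|^2\le|\xi|_*-\mu^2\xi_0\le C(1-\xi_0)+C|y|^2 .
\]

Let $S-T$ be a compactly supported cycle lying over a closed disc $B\subset D_{1-\tau}$. Retracting $y$ onto $\{|y|\le h\}$ fixes $T$ and does not increase $e_S(B)$. The form $\mu^2dx_1\wedge dx_2$, where $z=x_1+ix_2$, is closed. So the minimality of $T$ implies
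\begin{equation}\label{e:quasi}
e(B)\le Ce_S(B)+Ch^2|B| .
\end{equation}

Take for $S$ the image of $T$ under $(z,y)\mapsto(z,\zeta(z)y)$, where $\zeta=0$ on $D_\rho$ and $\zeta=1$ outside $D_{\rho'}$. Over $\bar D_\rho$ the current $S$ has no excess, so
\[
e(\bar D_\rho)\le Ce(\bar D_{\rho'}\setminus\bar D_\rho)+Ch^2(\rho'-\rho)^{-2}.
\]
Hole filling and the usual iteration give $e(D_{1-2\tau})\le C\tau^{-2}h^2$.

From now on $e$ is restricted to $D_{1-2\tau}$. Let $Me$ be its centered maximal function, let $\mathbf d$ be the density of its absolutely continuous part, and put $\lambda_0=C\tau^{-4}h^2$ with $C$ large.

\subsection{Truncation}
We claim that, for some $\epsilon>0$ and every $\lambda\in[\lambda_0,\epsilon]$, there is an anchored map $f_\lambda$ on $D_{1-3\tau}$ with sheets bounded by $h$ and
\begin{equation}\label{e:trunc}
\operatorname{Lip}(f_\lambda)\le C\sqrt\lambda,\qquad T=\bG_{f_\lambda}\ \text{ over }\ G_\lambda=\{Me\le\lambda\}.
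\end{equation}

We use \cite[Proposition 3.2]{DS3}, which does not require minimality. It concerns an integral current without boundary in the cylinder over a disc of radius $4\rho$, which projects with constant multiplicity $k\ge1$ and whose average excess is much smaller than $\lambda\le\epsilon$. It states that, over the part of the disc of radius $3\rho$ where the maximal function of the excess is at most $\lambda$, the current coincides with the graph of a $C\sqrt\lambda$-Lipschitz $k$-valued map.

Apply this on discs of radius comparable with $\tau$ to the cycle obtained by adding to $T$ the lower half disc with multiplicity $q$. The excess of this cycle is at most $e$. For distant points use the bound $h\le\tau\sqrt\lambda$. We find that, up to a null set, the slices define a $C\sqrt\lambda$-Lipschitz map $f:G_\lambda\cap D_{1-5\tau/2}\to\cA$. On the lower half disc its values lie in $\cA_0$, because there the slices of $T$ have degree $Q$ and mass less than $Q+1$.

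Moreover $\dist(f(z),\cA_0)\le C\sqrt\lambda\,\im z$ for $z\in G_\lambda\cap D_{1-3\tau}$ with $\im z>0$. If $\im z\ge\tau/10$ this follows from the height bound. Otherwise, by the weak $L^1$ estimate, $G_{C\lambda}$ fills most of the disc of radius $2\im z$ around $z$. It thus contains a point of the lower half plane, and we use the Lipschitz bound at level $C\lambda$.

We can therefore extend $\iota\circ f$, with Lipschitz constant $C\sqrt\lambda$, so that its last coordinate vanishes on the lower half disc. Composing with $\varrho$ and retracting each value onto $\{|y|\le h\}$ proves \eqref{e:trunc}. Note that $|Df_\lambda|^2\le C\mathbf d$ almost everywhere on $G_\lambda$.

\subsection{Higher integrability}
Let $\lambda_0\le\lambda\le\epsilon^4$, and let $x\in D_{1-4\tau}$ satisfy $Me(x)>\lambda$. Let $B^\rho$ be the largest closed disc centered at $x$ on which $e$ has average at least $\lambda$. Its radius satisfies $\rho\le c\,\tau(\lambda_0/\lambda)^{1/2}$, with $c$ as small as we wish. We claim that, if $\epsilon$ is small,
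\begin{equation}\label{e:rh}
\int_{B^{3\rho}}\sqrt{\mathbf d}\ge C^{-1}\sqrt\lambda\,\rho^2 .
\end{equation}

Rescale so that $\rho=1$; the last term of \eqref{e:quasi} keeps its original $h$. Let $f=f_{\lambda^{1/4}}$ and $\mathbf f=\iota\circ f$. All larger concentric discs have average at most $\lambda$, so $|B^3\setminus G_{\lambda^{1/4}}|\le C\lambda^{3/4}$. Over $B^3$ we therefore have
\[
\mathbf M(T-\bG_f)\le C\lambda^{3/4},\qquad \int|D\mathbf f|^2\le C\lambda,\qquad \int|D\mathbf f|\le C\int\sqrt{\mathbf d}+C\lambda^{7/8}.
\]
By the Sobolev--Poincar\'e inequality there is a constant vector $\mathbf a$ with $\|\mathbf f-\mathbf a\|_{L^2(B^2)}\le C\|D\mathbf f\|_{L^1(B^3)}$. If $B^2$ meets the lower half plane, we can take the last coordinate of $\mathbf a$ to be $0$.

Given a small $t>0$, choose an annulus of width $2t$ in $B^2\setminus B^1$ on which $\int|D\mathbf f|^2\le Ct\lambda$. Let $\zeta$ pass from $0$ to $1$ across its inner half, and put $w=\varrho(\mathbf a+\zeta(\mathbf f-\mathbf a))$. This map is anchored on $B^2$. In the outer half choose a circle over which the slice of $T-\bG_f$ has mass at most $C\lambda^{3/4}/t$. The slice is a cycle, so it has a filling of mass at most $C\lambda^{3/2}/t^2$ lying over the enclosed disc.

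Use $\bG_w$ plus this filling as a competitor in \eqref{e:quasi}. We get
\[
\lambda\le Ct\lambda+Ct^{-2}\Big(\int_{B^3}\sqrt{\mathbf d}+\lambda^{7/8}\Big)^2+Ct^{-2}\lambda^{3/2}+Ch^2 .
\]
Choosing first $t$ and then $\epsilon$ small, and recalling that $h^2\ll\lambda_0$, we obtain \eqref{e:rh}.

For a large constant $L$, the sets $\{\mathbf d\le\lambda/L\}$ and $\{\mathbf d>L\lambda\}$ contribute at most $CL^{-1/2}\sqrt\lambda\,\rho^2$ to the integral in \eqref{e:rh}. Hence
\[
\lambda\rho^2\le C\int_{B^{3\rho}\cap\{\lambda/L<\mathbf d\le L\lambda\}}\mathbf d .
\]
Apply Vitali's lemma to the discs $B^{3\rho}$, recalling that $e(B^{15\rho})\le C\lambda\rho^2$. For $r\le1-4\tau$ and $r'=r+3c\tau(\lambda_0/\lambda)^{1/2}$ it gives
\begin{equation}\label{e:geh}
e(D_r\setminus G_\lambda)+\lambda|D_r\setminus G_\lambda|\le C\big(I(\lambda/L,r')-I(L\lambda,r')\big),\qquad I(\lambda,r):=\int_{D_r\cap\{\mathbf d>\lambda\}}\mathbf d .
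\end{equation}
The left side is at least $I(L\lambda,r)$, so $I(L\lambda,r)\le\frac C{C+1}I(\lambda/L,r')$. Iterate this along a geometric sequence of levels; the total loss in radius is less than $\tau/2$. Using \eqref{e:geh} once more, we find $\gamma_0\in(0,1)$ such that, for $\lambda_0\le\lambda\le\epsilon^4$,
\begin{equation}\label{e:tail}
e(D_{1-5\tau}\setminus G_\lambda)+\lambda|D_{1-5\tau}\setminus G_\lambda|\le K^Ch^2(h^2/\lambda)^{\gamma_0}.
\end{equation}

\subsection{Conclusion}
Take $\lambda=h^{\gamma_0/2}$, which is in the allowed range if $C_0$ is large. Let $f=f_\lambda$ and $Z=D_{1-5\tau}\setminus G_\lambda$. Then (b) follows from \eqref{e:tail}. Integrating \eqref{e:tail} over the levels up to $\lambda$, and using the Lipschitz bound on $Z$, gives (a) for $\gamma\le\gamma_0$.

By the interior and boundary monotonicity formulas \cite{All}, $\|T\|(B_\rho(x))\ge\rho^2/C$ for $x\in\supp T$. A ball centered on $\supp T$ which misses the graph of $f$ carries only mass lying over $Z$. So (b) implies (c), with a smaller $\gamma$.

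For (d), compare $T$ with $T+\bG_w-\bG_f$. By (b), the masses in the metric \eqref{e:metric} satisfy
\[
\mathbf M_*(\bG_f)\le\mathbf M_*(\bG_w)+K^Ch^{2+\gamma}.
\]
For a nonnegative symmetric $2\times2$ matrix $S$,
\[
1+\tfrac12\operatorname{tr}S-C|S|^2\le\sqrt{\det(I+S)}\le1+\tfrac12\operatorname{tr}S .
\]
Let $\mathbf M_0$ be the mass of the graph of the zero map. With \eqref{e:metric}, these inequalities give
\begin{align*}
\mathbf M_*(\bG_w)&\le\mathbf M_0+\tfrac12\cJ(w)+C\|w\|_\infty\int\big(|Dw|^2+|w|^2\big),\\
\mathbf M_*(\bG_f)&\ge\mathbf M_0+\tfrac12\cJ(f)-C(h+\lambda)\int\big(|Df|^2+|f|^2\big).
\end{align*}
Together with (a), this proves (d). \qed

\section{A smooth boundary with infinite genus}\label{s:ex}

The example below is in the spirit of those in \cite{DDHM,DDH}, and uses the Euclidean metric.

\begin{propos}
There is a $C^\infty$ simple closed curve in $\R^4$ which bounds an area-minimizing current of infinite genus.
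\end{propos}

\begin{proof}
On the upper half plane let
\[
\Delta(z)=\exp\big(-(-iz)^{-1/2}\big)\sin\log(-iz).
\]
This function vanishes to infinite order at $0$. It has simple zeros at the points $ie^{k\pi}$, $k\in\mathbb Z$, and no zeros on $\R\setminus\{0\}$. Choose a square root $\sigma$ of $\Delta$ on each real half line. Then $\sigma$ is $C^\infty$ on $\R$ and flat at $0$.

Let $\mathcal C$ be the Cauchy integral of a compactly supported smooth function equal to $\sigma$ on $[-1,1]$. It is holomorphic off $\R$ and smooth up to $\R$ from each side, and its boundary values satisfy $\mathcal C_+-\mathcal C_-=\sigma$ on $[-1,1]$. Over $D_{1/2}$ consider the two complex curves
\[
\{\im z>0,\ (w+\mathcal C(z))^2=\Delta(z)\}\qquad\text{and}\qquad\{\im z<0,\ w=-\mathcal C(z)\}.
\]
Over $\R\setminus\{0\}$, the sheet $w=\sigma-\mathcal C_+$ of the first curve matches the second. By Morera's theorem they join holomorphically. The other sheet ends on the smooth arc $w=-\sigma-\mathcal C_+$.

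The resulting embedded complex curve has finite area. It has infinite genus, since it contains a double cover of a half disc with infinitely many branch points. For one of the two choices of the sign of $\sigma$ on the negative axis, its boundary is a single simple closed curve, smooth except for two corners over $z=\pm\frac12$. Round off these corners inside the surface. The integration current has no additional boundary at the point over $z=0$, and it is area-minimizing by Wirtinger's inequality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{All} W.~K. Allard, \emph{On the first variation of a varifold: boundary behavior}, Ann. of Math. 101 (1975), 418--446.

\bibitem{Alm} F.~J. Almgren, Jr., \emph{Almgren's big regularity paper}, World Scientific, 2000.

\bibitem{BDF} C.~Brena, C.~De Lellis and F.~Franceschini, \emph{$C^\infty$ rectifiability of stationary integral varifolds}, preprint, 2025.

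\bibitem{Ch} S.~X. Chang, \emph{Two-dimensional area minimizing integral currents are classical minimal surfaces}, J. Amer. Math. Soc. 1 (1988), 699--778.

\bibitem{DDH} C.~De Lellis, G.~De Philippis and J.~Hirsch, \emph{Nonclassical minimizing surfaces with smooth boundary}, J. Differential Geom. 122 (2022).

\bibitem{DDHM} C.~De Lellis, G.~De Philippis, J.~Hirsch and A.~Massaccesi, \emph{On the boundary behavior of mass-minimizing integral currents}, Mem. Amer. Math. Soc. 291 (2023).

\bibitem{DNS} C.~De Lellis, S.~Nardulli and S.~Steinbr\"uchel, \emph{Uniqueness of boundary tangent cones for $2$-dimensional area-minimizing currents}, Nonlinear Anal. 230 (2023).

\bibitem{DS1} C.~De Lellis and E.~Spadaro, \emph{$Q$-valued functions revisited}, Mem. Amer. Math. Soc. 211 (2011).

\bibitem{DS2} C.~De Lellis and E.~Spadaro, \emph{Center manifold: a case study}, Discrete Contin. Dyn. Syst. 31 (2011), 1249--1272.

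\bibitem{DS3} C.~De Lellis and E.~Spadaro, \emph{Regularity of area minimizing currents I: gradient $L^p$ estimates}, Geom. Funct. Anal. 24 (2014), 1831--1884.

\bibitem{DSS} C.~De Lellis, E.~Spadaro and L.~Spolaor, \emph{Regularity theory for $2$-dimensional almost minimal currents III: blowup}, J. Differential Geom. 116 (2020), 125--185.

\bibitem{DZ} C.~De Lellis and Z.~Zhao, \emph{Dirichlet energy-minimizers with analytic boundary}, Indiana Univ. Math. J. 72 (2023).

\bibitem{Fed} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{HS} R.~Hardt and L.~Simon, \emph{Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann. of Math. 110 (1979), 439--486.

\bibitem{HM} J.~Hirsch and M.~Marini, \emph{Uniqueness of tangent cones to boundary points of two-dimensional almost-minimizing currents}, preprint, 2019.

\bibitem{KW} B.~Krummel and N.~Wickramasekera, \emph{Analysis of singularities of area-minimizing currents}, Part I, preprint, 2023; Part III, arXiv:2607.13356.

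\bibitem{Le} H.~Lewy, \emph{On the boundary behavior of minimal surfaces}, Proc. Nat. Acad. Sci. U.S.A. 37 (1951), 103--110.

\bibitem{Sim} L.~Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem{Wh} B.~White, \emph{Classical area minimizing surfaces with real-analytic boundaries}, Acta Math. 179 (1997), 295--305.

\end{thebibliography}

\end{document}
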